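\documentclass[a4paper,11pt]{amsart}

\usepackage{amsmath, amsthm, amsfonts, amssymb}
\usepackage[bookmarks=false]{hyperref}

\title{Bimodules and subfactors of $q$-Araki-Woods factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{note}[thm]{Notation}
\numberwithin{equation}{section}

\newcommand{\B}{{\mathbb B}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\M}{{\mathbb M}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\bS}{{\mathbb S}}
\newcommand{\X}{{\mathbb X}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cO}{{\mathcal O}}
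\newcommand{\cP}{{\mathcal P}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\cY}{{\mathcal Y}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sK}{\mathsf{K}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\sN}{\mathsf{N}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\ot}{\otimes}
\newcommand{\ovt}{\,\bar{\otimes}\,}
\newcommand{\op}{{\rm op}}
\newcommand{\fin}{{\rm fin}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\begin{abstract}
For every $q\in(-1,1)\setminus\{0\}$ and every orthogonal representation $U:\R\to\cO(\sH_\R)$, we determine all subfactors with expectation $P\subset\Gamma_q(\sH_\R,U)''$ for which $L^2(P^\omega\ominus P)$ is not weakly coarse. After cutting by the relative commutant, they are stably conjugate to fixed point algebras $(\Gamma_q(\sL_\R,U)''\ot\M_n)^G$, where $\sL_\R$ is an infinite dimensional subrepresentation and $G$ is a compact group of Bogoliubov automorphisms. In a $q$-Gaussian factor these are exactly the subfactors that are not biexact. The proof rests on a structure theorem for arbitrary bimodules between $q$-Araki-Woods factors, which also shows that the factor remembers $q$ and $U$ whenever $\sH_\R$ is infinite dimensional.
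\end{abstract}
\maketitle

\section{Introduction}

The $q$-Araki-Woods algebra $\Gamma_q(\sH_\R,U)''$ was defined by Hiai \cite{Hia03} from a parameter $q\in(-1,1)$ and an orthogonal representation $U:\R\to\cO(\sH_\R)$. This family contains the free Araki-Woods factors of Shlyakhtenko \cite{Sh97}, where $q=0$, and the $q$-Gaussian algebras of Bo\.zejko and Speicher \cite{BS91}, where $U$ is trivial. Its members are factors as soon as $\dim(\sH_\R)\geq2$ \cite{KSW23}.

The known results on subalgebras mostly say that these factors behave like the free ones. Strong solidity, discovered by Ozawa and Popa for free group factors \cite{OP10} and extended to free Araki-Woods factors in \cite{BHV18}, was proved by Ding and Tan for almost periodic $U$ \cite{DT25} and by Isono for all $U$ \cite{Is26}.

The isomorphism problem gives a different picture. For finite dimensional $\sH_\R$ and small $|q|$ the factor is a free one \cite{GS14,Nel15}, but Caspers, building on \cite{BCKW23}, showed that this is false for $q$-Gaussian factors with $q\neq0$ and infinitely many generators \cite{Cas23}. Let us say that a von Neumann algebra $P$ satisfies \emph{condition} (AO) if the $P$-$P$ bimodule $L^2(P^\omega\ominus P)$ is weakly coarse. This form of the Akemann-Ostrand condition holds for biexact algebras \cite{DP23}, and in particular for free Araki-Woods factors. Ding and Tan \cite[Theorem 5.2]{DT25} proved that it fails for $q\neq0$ under a spectral assumption, which is met when $U$ has a weakly mixing part or is infinite dimensional with bounded spectrum. More recently, Ding and Yang recovered $q$ from the $q$-Gaussian factor with infinitely many generators \cite{DY26}, and Isono found a continuum of non-isomorphic $q$-Araki-Woods factors with the same $\tau$-invariant \cite{Is26}.

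In this article we decide condition (AO) for every subfactor with expectation of every $q$-Araki-Woods factor. Let $q\neq0$. Take an infinite dimensional subrepresentation $\sL_\R\subset\sH_\R$, a compact group $G$ of orthogonal operators on $\sL_\R$ commuting with $U$, and an irreducible projective representation of $G$ on $\C^n$. Then the fixed point algebra
$$(\Gamma_q(\sL_\R,U)''\ot\M_n)^G$$
fails (AO). Our main result, Theorem~\ref{thm: subfactors}, says that every irreducible subfactor with expectation that fails (AO) is one of these, up to amplification and unitary conjugacy, and that it determines $\sL_\R$ and $G$. Corollary~\ref{cor: all subfactors} removes irreducibility. For $q$-Gaussian factors we show that all the remaining subfactors are biexact. The special case of the whole factor is the theorem of Ding and Tan with no spectral assumption. As another consequence, if $\dim(\sH_\R)=\infty$ then every irreducible finite index subfactor has integer index (Corollary~\ref{cor: index}).

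The main tool is a dichotomy for arbitrary bimodules between $\Gamma_p(\sK_\R,V)''$ and $\Gamma_q(\sH_\R,U)''$ (Theorem~\ref{thm: bimodules}). On one summand, the left and right actions of weakly null sequences of bounded length are asymptotically orthogonal. The other summand is zero unless $p=q$, and it is a direct integral of bimodules given by the second quantizations of \cite{HR11,Wa17}. To prove this we consider weak limits of operators $\xi\mapsto y_n^*\xi z_n$. On the Fock space such limits produce the Ornstein-Uhlenbeck semigroup, an observation that goes back to \cite{BKS97}. We show that in any bimodule they obey a Yang-Baxter equation, and that this equation splits the generators into creation and annihilation operators. Reading off $q$ from the exchange of two letters is also the starting point of \cite{DY26}. The algebra of left and right creation operators and its lowest weight modules were studied, for one generator, by Lin and Stanford \cite{LS23}.

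The dichotomy also settles the isomorphism problem in infinite dimension: if $q\neq0$ and $\dim(\sH_\R)=\infty$, then $\Gamma_q(\sH_\R,U)''$ remembers $q$ and $U$ (Theorem~\ref{thm: classification}). Two questions remain open here. We do not classify the factors of finite dimensional representations, and for nontrivial $U$ we do not prove that the subfactors satisfying (AO) are biexact.

\section{Preliminaries and notations}\label{sec: prelim}

Inner products are conjugate linear in the first variable, representations of $\R$ are strongly continuous, and expectations are faithful and normal. Hilbert spaces and preduals are separable, except for those built from ultrapowers.

Suppose $M$ has a faithful normal state with vector $\Omega\in L^2M$. A vector $\eta$ in a right $M$-module is \emph{left bounded} if $L_\eta:\Omega x\mapsto\eta x$ is bounded. A vector $\zeta$ in a left $M$-module is \emph{right bounded} if $R_\zeta:x\Omega\mapsto x\zeta$ is bounded. When no confusion can arise we also write $L_\eta$ and $R_\zeta$ for $L_\eta\ot1$ and $1\ot R_\zeta$, so that $\eta\ot\zeta=L_\eta\zeta=R_\zeta\eta$ in the relative tensor product \cite[Section IX.3]{Ta03}. An $N$-$M$ bimodule is \emph{weakly coarse} if the representation of $N\ot_{\rm alg}M^\op$ on it is min-continuous.

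\subsection{$q$-Araki-Woods factors}
A representation $U:\R\to\cO(\sH_\R)$ realizes $\sH_\R$ as a standard real subspace of a Hilbert space $\sH$ \cite{Sh97}. Let $S=J\Delta^{1/2}$ be its Tomita operator, so that $\Delta^{it}$ extends $U_{-t}$. The space $\sH_\R'=J\sH_\R$ consists of the vectors having real inner product with $\sH_\R$, and is the fixed space of $S^*$. We call a vector \emph{analytic} if it has compact spectrum with respect to $\log\Delta$. If a bounded operator $T:\sK\to\sH$ satisfies $T\sK_\R\subset\sH_\R$ and $T^*\sH_\R\subset\sK_\R$, then it intertwines the operators $S$ and the operators $S^*$, and hence the two representations.

Let $\sN$ be the number operator on the $q$-Fock space $\cF_q(\sH)$, and $\Pi_n$ the projection onto tensors of degree $n$. The left and right creation operators satisfy
\begin{equation}\label{eq: CCR}
\begin{gathered}
\ell(h)^*\ell(k)=\la h,k\ra+q\ell(k)\ell(h)^*,\qquad r(h)^*r(k)=\la h,k\ra+qr(k)r(h)^*,\\
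[\ell(h),r(k)]=0,\qquad[\ell(h)^*,r(k)]=[r(h)^*,\ell(k)]=\la h,k\ra q^{\sN}.
\end{gathered}
\end{equation}
For an orthonormal family $(k_i)$ one has \cite[Lemma 2.1]{Hia03}
\begin{equation}\label{eq: row}
\Big\|\sum_i\ell(k_i)\ell(k_i)^*\Big\|\leq(1-|q|)^{-1}.
\end{equation}

The algebra $M=\Gamma_q(\sH_\R,U)''$ is generated by the operators $W(h)=\ell(h)+\ell(Sh)^*$. We always equip it with the vacuum state, so that $L^2M=\cF_q(\sH)$. Its modular operator acts letter by letter as $\Delta$, and its modular conjugation acts as $J$ and reverses the letters. On any right $M$-module we denote by $W_r(h)$ the right multiplication by $W(Jh)^*$. This operator is self-adjoint for $h\in\sH_\R'$, and on $L^2M$ it equals $r(h)+r(S^*h)^*$.

Until the end of Section~\ref{sec: structure} we fix $p,q\in(-1,1)\setminus\{0\}$ and put
$$N=\Gamma_p(\sK_\R,V)'',\qquad M=\Gamma_q(\sH_\R,U)''.$$

\subsection{Fock bimodules}
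Let $\cT(\sK,\sH)$ be the set of contractions $T:\sK\to\sH$ with $T\sK_\R\subset\sH_\R$. It is compact and metrizable in the weak operator topology. Write $\cF_q(T)=\oplus_nT^{\ot n}$. When $p=q$, there is a normal u.c.p.\ map $\Gamma_q(T):N\to M$ with $\Gamma_q(T)(x)\Omega=\cF_q(T)x\Omega$ \cite[Theorem 3.4]{Wa17}. We denote by $\cL(T)$ the associated $N$-$M$ bimodule. It has a cyclic vector $\xi_T$ with
$$\la x\xi_T,\xi_Ty\ra=\la\cF_q(T)x\Omega,\Omega y\ra,\qquad x\in N,\ y\in M.$$
This formula shows that the conjugate of $\cL(T)$ is $\cL(JT^*J)$, and that $\cL(0)$ is the coarse bimodule.

A \emph{Fock bimodule} is a direct integral $\int_X^\oplus\cL(T_x)\,d\mu(x)$ over a standard measure space. We identify $g\in L^2(X)$ with the vector $(g(x)\xi_{T_x})_x$, which is left and right bounded. For a bounded Borel function $f$ on $\cT(\sK,\sH)$, we write $f(T)$ for the diagonal operator given by $x\mapsto f(T_x)$.

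\begin{lem}\label{lem: lowest weight}
Let $\cE$ be an $N$-$M$ bimodule. Suppose that for analytic $k\in\sK_\R$ and $h\in\sH_\R'$ we are given $a(k),b(h)\in\B(\cE)$ with
\begin{gather*}
W(k)=a(k)+a(k)^*,\qquad W_r(h)=b(h)+b(h)^*,\qquad[a(k),b(h)]=0,\\
a(k)^*a(k')=\la k,k'\ra+pa(k')a(k)^*,\qquad b(h)^*b(h')=\la h,h'\ra+qb(h')b(h)^*.
\end{gather*}
Put $C(k,h)=[a(k)^*,b(h)]$ and let $\cG$ be the common kernel of all $a(k)^*$ and $b(h)^*$. The bimodule $\overline{N\cG M}$ generated by $\cG$ is the closed span of the spaces $a(k_1)\cdots a(k_n)b(h_m)\cdots b(h_1)\cG$, and it reduces all $a(k)$ and $b(h)$.

If $p\neq q$, it is a multiple of the coarse bimodule. If $p=q$, there is a unique spectral measure $F$ on $\cT(\sK,\sH)$, acting on $\cG$, with $C(k,h)_{\mid\cG}=\int\la Tk,h\ra\,dF(T)$, and
\begin{equation}\label{eq: coefficient}
\la x\xi',\xi y\ra=\int\la\cF_q(T)x\Omega,\Omega y\ra\,d\la\xi',F(T)\xi\ra,\qquad\xi,\xi'\in\cG.
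\end{equation}
In particular $\overline{N\cG M}$ is then a Fock bimodule, provided it is separable.
\end{lem}
\begin{proof}
Expanding $[W(k),W_r(h)]=0$ gives $C(k,h)=[b(h)^*,a(k)]$, so $C=C(k,h)$ is self-adjoint. Take the commutator of the relation for $a$ with $b(h)$, and of the relation for $b$ with $a(k)$. We obtain
$$Ca(k')=p\,a(k')C,\qquad Cb(h')=q\,b(h')C.$$
Together with their adjoints, these identities give $C\cG\subset\cG$ and $pCC'=qC'C$ for every $C'=C(k',h')$. If $p\neq q$, the choice $C'=C$ yields $C=0$. If $p=q$, the operators $C(k,h)$ commute. The relations also show that $a(k)^*$ and $b(h)^*$ lower by one the number of creation operators applied to $\cG$. The first assertion follows by induction on that number.

For $\xi\in\cG$, the $q$-commutation relations show that the Wick word of $k_1\ot\cdots\ot k_n$ sends $\xi$ to $a(k_1)\cdots a(k_n)\xi$. Likewise the right Wick word of $h_1\ot\cdots\ot h_m$ sends $\xi$ to $b(h_m)\cdots b(h_1)\xi$. Moving the annihilation operators to the right, we find
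\begin{multline}\label{eq: moments}
\la a(k_1)\cdots a(k_n)\xi',b(h_m)\cdots b(h_1)\xi\ra\\
=\delta_{n,m}\sum_{\sigma\in S_n}q^{{\rm inv}(\sigma)}\Big\la\xi',\prod_iC(k_i,h_{\sigma(i)})\xi\Big\ra.
\end{multline}
When all $C(k,h)$ vanish, these are the coefficients of a multiple of the coarse bimodule.

Let $p=q$. The case $n=m=1$ and the Cauchy-Schwarz inequality give
$$\Big\|\sum_{i,j}\bar\lambda_i\lambda_j'\,C(k_i,h_j)_{\mid\cG}\Big\|\leq\Big\|\sum_i\lambda_ik_i\Big\|\,\Big\|\sum_j\lambda_j'h_j\Big\|.$$
So every character of the abelian ${\rm C}^*$-algebra generated by the $C(k,h)_{\mid\cG}$ has the form $C(k,h)\mapsto\la Tk,h\ra$ for a unique contraction $T$. These numbers are real, so $T\sK_\R\subset\sH_\R$. This defines $F$, and \eqref{eq: moments} becomes \eqref{eq: coefficient}. Decomposing $\cG$ into cyclic subspaces for $F$ gives the last assertion.
\end{proof}

\begin{lem}\label{lem: fusion}
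Let $p=q$, $T\in\cT(\sK,\sH)$ and $T'\in\cT(\sH,\sL)$. Then $\cL(T)\ot_M\cL(T')$ embeds, measurably in $(T,T')$, into a bimodule of the form $\bigoplus_{m\geq0}\cL(q^mT'T)^{\oplus d_m}$. The summand with $m=0$ is generated by $\xi_T\ot\xi_{T'}$.
\end{lem}
\begin{proof}
Let $\sE$ be a Hilbert space containing isometric copies of $\sK$ and $\sH$ such that $\la k,h\ra_\sE=\la Tk,h\ra$. Let $\cV\subset\cF_q(\sE)$ be the common kernel of the $\ell(k)^*$, $k\in\sK$. Concatenation $\cF_q(\sK)\ot\cV\to\cF_q(\sE)$ is isometric by \eqref{eq: CCR}, onto by induction on the degree, and intertwines the operators $\ell(k)$. Thus $\cF_q(\sE)$ is a normal left $N$-module, and in the same way a normal right $M$-module. The two actions commute by \eqref{eq: CCR}. Lemma~\ref{lem: lowest weight} applies with $a=\ell$, $b=r$ and $C(k,h)=\la Tk,h\ra q^\sN$. Here $\cG$ is graded, and it generates $\cF_q(\sE)$ by induction on the degree. Hence $\cF_q(\sE)$ is a direct sum of multiples of the $\cL(q^mT)$, where $m$ is the degree in $\cG$, and $\Omega$ generates the summand with $m=0$.

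Now embed $\sK$ in $\sK\oplus\sH$ by $k\mapsto(1-T^*T)^{1/2}k\oplus Tk$, and $\sL$ in $\sH\oplus\sL$ by $l\mapsto T'^*l\oplus(1-T'T'^*)^{1/2}l$. Then $\cL(T)\subset\cF_q(\sK\oplus\sH)$ and $\cL(T')\subset\cF_q(\sH\oplus\sL)$. As above we may write these spaces as $\cV_r\ot\cF_q(\sH)$ and $\cF_q(\sH)\ot\cV_\ell$. Their relative tensor product is $\cV_r\ot\cF_q(\sH)\ot\cV_\ell$, and we map it into $\cF_q(\sK\oplus\sH\oplus\sL)$ by concatenation. The space $\cV_\ell$ is killed by the left annihilation operators of all of $\sK\oplus\sH$, so this map is isometric and left modular. By symmetry it is right modular. It remains to apply the first paragraph to $T'T$ and $\sE=\sK\oplus\sH\oplus\sL$. Neither this space nor the concatenation map depends on $(T,T')$, so the construction is measurable.
\end{proof}

\subsection{Ultraproduct von Neumann algebras}
Fix a free ultrafilter $\omega$ on $\N$. All limits in $n$ are taken along $\omega$. For a von Neumann algebra $B$ with a faithful normal state, let $B^\omega$ be the Ocneanu ultrapower, $E_B:B^\omega\to B$ the weak limit, and $\cH_B=L^2(B^\omega)$. We use three facts from \cite[Sections 3 and 4]{AH14}.
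\begin{enumerate}
\item[(a)] The space $\cH_B$ is a subspace of the Hilbert space ultrapower of $L^2B$, on which $J$ and $\Delta^{it}$ act termwise.
\item[(b)] Bounded sequences whose modular spectra lie in a fixed compact set define elements of $B^\omega$, and these span a dense subspace of $\cH_B$.
\item[(c)] Every bounded sequence in $B$ can be written as $b_n'+c_n+d_n^*$, where $(b_n')$ defines an element of $B^\omega$ and $c_n,d_n\to0$ boundedly and strongly.
\end{enumerate}

\begin{lem}\label{lem: AO}
Biexact von Neumann algebras, and in particular free Araki-Woods factors, satisfy {\rm(AO)}. This condition passes to subalgebras with expectation, to amplifications, and to finite index extensions of factors.
\end{lem}
\begin{proof}
The first statement comes from \cite[Section 7]{DP23}; see \cite[Lemma 2.1]{DT25}. Subalgebras and amplifications are handled by restricting and amplifying the bimodule. If $P\subset Q$ has finite index, a finite Pimsner-Popa basis gives $L^2(Q^\omega\ominus Q)\cong L^2Q\ot_PL^2(P^\omega\ominus P)$ as $Q$-$P$ bimodules. Since $L^2Q\subset L^2Q\ot_PL^2Q$, the $Q$-$Q$ bimodule $L^2(Q^\omega\ominus Q)$ embeds in $L^2Q\ot_PL^2(P^\omega\ominus P)\ot_PL^2Q$. The latter is weakly coarse if $P$ satisfies (AO).
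\end{proof}

Operators on $L^2M$ act termwise on its ultrapower. By (b), the maps $\Gamma_q(t)$, $0<t<1$, show that $t^\sN$ preserves $\cH_M$, and hence so does each $\Pi_n$. We obtain a decomposition into $M$-$M$ bimodules
$$\cH_M=L^2M\oplus\cH_M^\fin\oplus\cH_M^\infty,$$
where $\cH_M^\infty$ is the common kernel of the $\Pi_n$. Note that $\cH_M^\fin=0$ if $\dim(\sH)<\infty$. A vector of $\Pi_j\cH_M$, $j\geq1$, is \emph{primitive of degree $j$} if it is killed by all $\ell(h)^*$ and $r(h)^*$. Such vectors form a closed subspace $\cP_M^j$, which is invariant under $J$ and $\Delta^{it}$.

\begin{lem}\label{lem: ultrapower}
The bimodule $\cH_M^\infty$ is weakly coarse, and $\cH_M^\fin$ is generated by primitive vectors. If $\zeta\in\cP_M^j$ is a unit vector and $s=q^j$, then
$$\la x\zeta,\zeta y\ra=\la s^\sN x\Omega,\Omega y\ra,\qquad x,y\in M.$$
The isometries $L_\zeta$ and $R_\zeta$ raise degrees by $j$, and $\ell(h)^*L_\zeta=sL_\zeta\ell(h)^*$.
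\end{lem}
\begin{proof}
Let $A$ be the ${\rm C}^*$-algebra generated by the $W(h)$, and let $\X\subset\B(L^2M)$ be the hereditary ${\rm C}^*$-subalgebra generated by the $\Pi_n$. Isono proved that the multiplication map from $A\ot_{\rm alg}JAJ$ to the quotient by $\X$ of the multiplier algebra of $\X$ is min-continuous \cite[Theorem A]{Is26}. As $\X$ vanishes on $\cH_M^\infty$, the representation of $A\ot_{\rm alg}JAJ$ on $\cH_M^\infty$ is min-continuous. It is binormal and $A$ is exact \cite{KN11}, so min-continuity extends to $M\ot_{\rm alg}JMJ$ by \cite[Lemma 9.2.9]{BO08}.

For real $k$ and $h$, the operators $\ell(k)$ and $r(h)$ are the degree raising parts of $W(k)$ and $W_r(h)$, so they preserve $\cH_M^\fin$. Lemma~\ref{lem: lowest weight} applies there with $\cG=\oplus_j\cP_M^j$, and $C(k,h)=q^j\la k,h\ra$ on $\cP_M^j$. This gives the coefficient formula, and $\cG$ generates by induction on the degree. Finally $L_\zeta(h_1\ot\cdots\ot h_n)=r(h_n)\cdots r(h_1)\zeta$, so the last identity follows from \eqref{eq: CCR}.
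\end{proof}

\section{Bimodules between $q$-Araki-Woods factors}\label{sec: bimod}

Let $\cE$ be an $N$-$M$ bimodule. The space $\cH_N\ot_N\cE$ is the completion of $N^\omega\ot_{\rm alg}\cE$ for the seminorm determined by $\|y\ot\xi\|^2=\la\xi,E_N(y^*y)\xi\ra$. Hence $y\ot\xi\mapsto(y_n\xi)_n$ embeds it in the Hilbert space ultrapower of $\cE$. Similarly $\xi\ot z\mapsto(\xi z_n)_n$ embeds $\cE\ot_M\cH_M$. We thus obtain a bimodular contraction
\begin{equation}\label{eq: exchange}
\begin{gathered}
\Sigma=\Sigma_\cE:\cE\ot_M\cH_M\to\cH_N\ot_N\cE,\\
\la y\ot\xi',\Sigma(\xi\ot z)\ra=\lim_n\la y_n\xi',\xi z_n\ra.
\end{gathered}
\end{equation}
This definition makes sense for any two $\sigma$-finite von Neumann algebras and involves no state. It is natural: $\Sigma_{\cE'}(Z\ot1)=(1\ot Z)\Sigma_\cE$ for every bounded bimodular map $Z:\cE\to\cE'$.

We say that $\cE$ is \emph{opaque} if $\Sigma(\cE\ot_M\cH_M^\fin)$ is orthogonal to $\cH_N^\fin\ot_N\cE$. The coarse bimodule is opaque, because there the limit in \eqref{eq: exchange} depends only on $E_N(y)$ and $E_M(z)$. This section is devoted to the following dichotomy.

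\begin{thm}\label{thm: bimodules}
Every $N$-$M$ bimodule $\cE$ has a largest opaque sub-bimodule $\cE^0$, and bimodular maps respect the decomposition $\cE=\cE^0\oplus\cE^1$, where $\cE^1=\cE\ominus\cE^0$. If $p\neq q$, then $\cE^1=0$. If $p=q$, then $\cE^1$ is a Fock bimodule.
\end{thm}

We first set up the operators used in the proof.

\begin{note}\label{note: Psi}
For $\eta\in\cH_N$ left bounded and $\zeta\in\cH_M$ right bounded, put
$$\Psi(\eta,\zeta)=L_\eta^*\Sigma R_\zeta\in\B(\cE).$$
Thus $\Psi(y\Omega,\Omega z)\xi$ is the weak limit of $y_n^*\xi z_n$. Bimodular maps intertwine these operators. Since $\Sigma$ is bimodular and primitive vectors generate, $\cE$ is opaque if and only if $\Psi(\eta,\zeta)=0$ for all primitive $\eta$ and $\zeta$.

Let $S$ also denote the Tomita operators of the ultrapowers. For primitive $\eta\in{\rm dom}(S)$ and $\zeta\in{\rm dom}(S^*)$ we have
$$\Psi(\eta,\zeta)^*=\Psi(S\eta,S^*\zeta).$$
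Indeed, this is clear for $y\Omega$ and $\Omega z$. It extends to $\eta$ and $\Omega z$ by approximating $\eta$ in the graph norm and testing against vectors of $\cE$ that are bounded for $N$. It then extends to $\zeta$ by testing against vectors that are bounded for $M$. In the same way, on the conjugate bimodule $\bar\cE$ the operator $\Psi(J\zeta,J\eta)$ is the conjugate of $\Psi(\eta,\zeta)^*$.

A \emph{test operator} is a self-adjoint operator $\Psi=\Psi(\eta,\zeta)$, where $\eta=S\eta$ and $\zeta=S^*\zeta$ are primitive unit vectors. Such vectors are total in the spaces of primitive vectors, and $\|\Psi(\eta,\zeta)\|\leq\|\eta\|\|\zeta\|$ on those spaces. So $\cE$ is opaque if and only if all its test operators vanish.
\end{note}

\begin{lem}\label{lem: YB}
If $\cE$ is an $N$-$B$ bimodule and $\cE'$ is a $B$-$M$ bimodule, then $\Sigma_{\cE\ot_B\cE'}=(\Sigma_\cE\ot1)(1\ot\Sigma_{\cE'})$. Consequently, for an $N$-$M$ bimodule $\cE$ and $\Sigma^{(2)}=(1\ot\Sigma_\cE)(\Sigma_\cE\ot1)$, one has
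\begin{equation}\label{eq: YB}
\Sigma^{(2)}(1\ot\Sigma_{\cH_M})=(\Sigma_{\cH_N}\ot1)\Sigma^{(2)}
\end{equation}
on $\cE\ot_M\cH_M\ot_M\cH_M$.
\end{lem}
\begin{proof}
Take left bounded $\alpha,\alpha'\in\cE$, vectors $\beta,\beta'\in\cE'$, and $y\in N^\omega$, $z\in M^\omega$. Put $b_n=L_\alpha^*y_nL_{\alpha'}\in B$ and write $b_n=b_n'+c_n+d_n^*$ as in (c). For $w\in B^\omega$,
$$\la y\ot\alpha',\Sigma_\cE(\alpha\ot w)\ra=\lim_n\la b_n\Omega,\Omega w_n\ra=\la b'\Omega,\Omega w\ra,$$
because $c_n\Omega\to0$ and $d_n\Omega w_n\to0$. Hence $L_\alpha^*\Sigma_\cE^*L_{y\ot\alpha'}=L_{b'\Omega}$. Since also $c_n\beta'\to0$ and $d_n\beta z_n\to0$, we get
\begin{align*}
\lim_n\la y_n\alpha'\ot\beta',\alpha\ot\beta z_n\ra&=\lim_n\la b_n\beta',\beta z_n\ra=\la b'\ot\beta',\Sigma_{\cE'}(\beta\ot z)\ra\\
&=\la y\ot\alpha'\ot\beta',(\Sigma_\cE\ot1)(\alpha\ot\Sigma_{\cE'}(\beta\ot z))\ra.
\end{align*}
This proves the first formula. Naturality, applied to the bimodular map $\Sigma_\cE$ itself, gives $\Sigma_{\cH_N\ot\cE}(\Sigma_\cE\ot1)=(1\ot\Sigma_\cE)\Sigma_{\cE\ot\cH_M}$. Expanding both sides with the first formula yields \eqref{eq: YB}.
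\end{proof}

\begin{lem}\label{lem: exchange}
Let $\zeta\in\cP_M^j$ be a unit vector, $s=q^j$ and $\rho=q^{j^2}$. For analytic $h\in\sH$ put $u_h=r(h)\zeta-s\ell(h)\zeta$ and $w_h=\ell(h)\zeta-s\,r(h)\zeta$. Then $\Sigma=\Sigma_{\cH_M}$ satisfies
\begin{align}
\Sigma(\zeta\ot\zeta)&=\Sigma^*(\zeta\ot\zeta)=\rho\,\zeta\ot\zeta,\label{eq: R0}\\
\Sigma(\zeta\ot w_h)&=\rho s\,w_h\ot\zeta,\label{eq: R1}\\
\Sigma(u_h\ot w_{h'})&=\rho qs^2\,w_{h'}\ot u_h+\rho(1-s^2)^2\la Sh,h'\ra\,\zeta\ot\zeta.\label{eq: R2}
\end{align}
\end{lem}
\begin{proof}
Put $\cK=\overline{M\zeta M}$ and $D=s^\sN$. Let $L,R:L^2M\to\cK$ be $L_\zeta$ and $R_\zeta$. By naturality $\Sigma$ maps $\cK\ot_M\cH_M$ into $\cH_M\ot_M\cK$. Lemma~\ref{lem: ultrapower} and \eqref{eq: exchange} give
$$R^*L=D\ \text{ on }L^2M,\qquad(1\ot R)^*\Sigma(L\ot1)=D\ \text{ on }\cH_M.$$
With $x=W(h)$ we have $L_{u_h}=Lx-sxL$ and
$$L_{w_h}=xL-sLx=\ell(h)L-sL\ell(h).$$
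Define $\hat\zeta=D$ and $\hat u_h=Dx-sxD=(1-s^2)D\ell(Sh)^*$. The maps $R$ and $\Sigma$ are left modular. So for $v\in\{\zeta,u_h\}$ and left bounded $v'\in\cH_M$,
$$(1\ot R)^*L_{\Sigma(v\ot v')}=\hat vL_{v'},\qquad(1\ot R)^*L_{v'\ot v}=L_{v'}\hat v.$$
The range of $1\ot R$ generates $\cH_M\ot_M\cK$ as a right module. Hence a left bounded vector $\vartheta$ in this space is determined by $(1\ot R)^*L_\vartheta$.

Counting degrees gives $DL=\rho LD$ and $DL_{w_h}=\rho sL_{w_h}D$. These identities prove \eqref{eq: R0} for $\Sigma$, and \eqref{eq: R1}. The formula for $\Sigma^*$ follows in the same way from $DR=\rho RD$, with left and right exchanged. Finally, \eqref{eq: CCR} and Lemma~\ref{lem: ultrapower} give
$$\ell(Sh)^*L_{w_{h'}}=(1-s^2)\la Sh,h'\ra L+qs\,L_{w_{h'}}\ell(Sh)^*.$$
Multiplying on the left by $(1-s^2)D$, we obtain
$$\hat u_hL_{w_{h'}}=\rho(1-s^2)^2\la Sh,h'\ra L\hat\zeta+\rho qs^2L_{w_{h'}}\hat u_h,$$
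which is \eqref{eq: R2}.
\end{proof}

\begin{lem}\label{lem: ladder}
Let $\Psi=\Psi(\eta,\zeta)$ be a nonzero test operator on $\cE$, with $\eta\in\cP_N^i$ and $\zeta\in\cP_M^j$. Then $\cE_\Psi=(\ker\Psi)^\perp$ is a sub-bimodule, and it carries operators $a(k)$, $b(h)$ as in Lemma~\ref{lem: lowest weight} with
$$\Psi a(k)=p^ia(k)\Psi,\qquad\Psi b(h)=q^jb(h)\Psi.$$
The corresponding space $\cG=\cG_\Psi$ generates $\cE_\Psi$.
\end{lem}
\begin{proof}
We keep the notation of Lemma~\ref{lem: exchange}. For right bounded $v,v'\in\cH_M$,
$$L_{\eta\ot\eta}^*\Sigma^{(2)}R_{v\ot v'}=\Psi(\eta,v')\Psi(\eta,v).$$
By \eqref{eq: YB}, and by \eqref{eq: R0} for $N$, the left side is multiplied by $p^{i^2}$ when $v\ot v'$ is replaced with $\Sigma_{\cH_M}(v\ot v')$. For $v=v'=\zeta$ this reads $\rho\Psi^2=p^{i^2}\Psi^2$, so $p^{i^2}=\rho$.

Let $h\in\sH_\R'$ be analytic and $Y=W_r(h)$. We have $R_{r(h)\zeta}=W_r(h)R_\zeta$ and $R_{\ell(h)\zeta}=R_\zeta W_r(h)$. Therefore $\Psi(\eta,w_h)=(1-s^2)A(h)$ and $\Psi(\eta,u_h)=(1-s^2)A(h)^*$, where
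$$A(h)=(1-s^2)^{-1}(\Psi Y-sY\Psi).$$
For $h,h'\in\sH_\R'$ one has $\la Sh,h'\ra=\la h',h\ra$. After cancelling $\rho$, the relations \eqref{eq: R1} and \eqref{eq: R2} become
\begin{equation}\label{eq: A}
A(h)\Psi=s\Psi A(h),\qquad A(h')A(h)^*=qs^2A(h)^*A(h')+\la h',h\ra\Psi^2.
\end{equation}
In particular $A(h)$ and $A(h)^*$ preserve $\ker\Psi$. If $\Psi\xi=0$, the identity $\Psi Y=A(h)+sA(h)^*$ gives $\Psi^2Y\xi=0$, so $\Psi Y\xi=0$. Thus $\ker\Psi$ is a right submodule.

We now work on $\cE_\Psi$. Let $Q_n$ be the spectral projection of $|\Psi|/\|\Psi\|$ for the interval $(|s|^{n+1},|s|^n]$, so that $\sum_{n\geq0}Q_n=1$ and $Q_{-1}=0$. By \eqref{eq: A}, $A(h)Q_n=Q_{n-1}A(h)$. Since $\Psi$ is injective, $Q_mYQ_n=0$ unless $m=n\pm1$. Put $b(h)=\sum_nQ_{n+1}YQ_n$. Then $Y=b(h)+b(h)^*$. The raising parts of $Y\Psi=A(h)^*+sA(h)$ and of $\Psi Y$ are
$$b(h)\Psi=A(h)^*,\qquad\Psi b(h)=sA(h)^*=sb(h)\Psi.$$
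The second relation in \eqref{eq: A} now reads
$$\Psi\big(b(h')^*b(h)-qb(h)b(h')^*-\la h',h\ra\big)\Psi=0,$$
and we may cancel $\Psi$.

The same argument applied to $\bar\cE$ shows that $\ker\Psi$ is a left submodule, and produces the $a(k)$. In the expansion of $[W(k),W_r(h)]=0$, the four terms are eigenvectors of $\Ad|\Psi|^{\sqrt{-1}\,t}$, $t\in\R$, with frequencies $\pm\log|p^i|\pm\log|q^j|$. Only $[a(k),b(h)]$ has frequency $\log|p^i|+\log|q^j|$, so it vanishes.

Finally, $\Psi$ preserves $\cG$. Hence $\cE_\Psi\ominus\overline{N\cG M}$ reduces $\Psi$ and all $a(k)$, $b(h)$. Suppose it is nonzero, and let $c>0$ be the norm of $\Psi$ on it. Its spectral subspace for $|\Psi|>c\max(|p^i|,|q^j|)$ is nonzero and is killed by all $a(k)^*$ and $b(h)^*$. That subspace would lie in $\cG$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: bimodules}]
Let $\cE^0$ be the common kernel of the test operators. It is a sub-bimodule by Lemma~\ref{lem: ladder}, and it is the largest opaque one by Notation~\ref{note: Psi}. A bimodular map and its adjoint both intertwine test operators, so they respect $\cE^0$ and $\cE^1$.

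Every nonzero sub-bimodule of $\cE^1$ has a nonzero test operator $\Psi$. If $p\neq q$, Lemmas~\ref{lem: ladder} and~\ref{lem: lowest weight} make $\cE_\Psi$ a multiple of the coarse bimodule. This is impossible, because the coarse bimodule is opaque. If $p=q$, the same lemmas show that every nonzero sub-bimodule of $\cE^1$ contains a nonzero Fock bimodule, and we conclude by maximality.
\end{proof}

We will also need to know that the contractions in Theorem~\ref{thm: bimodules} are determined by the bimodule.

\begin{prop}\label{prop: uniqueness}
Let $p=q$ and let $\cE=\int^\oplus_X\cL(T_x)\,d\mu(x)$ be a Fock bimodule.
\begin{enumerate}
\item The map $\Sigma_\cE$ intertwines the projections onto $\cE\ot_M\cH_M^\fin$ and onto $\cH_N^\fin\ot_N\cE$. Hence the tensor product of $\cE$ with an opaque bimodule is opaque.
\item Suppose $\cE^0=0$, and let $Z$ be a bimodular map from $\cE$ to another Fock bimodule. Then $Zf(T)=f(T)Z$ for every bounded Borel function $f$.
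\end{enumerate}
\end{prop}
\begin{proof}
For $g,g'\in L^2(X)$, $\eta=(\eta_n)\in\cH_N$ and $v=(v_n)\in\cH_M$, the definitions give
\begin{equation}\label{eq: Fock exchange}
\la\eta\ot g',\Sigma(g\ot v)\ra=\lim_n\int_X\overline{g'}g\,\la\cF_q(T_x)\eta_n,v_n\ra\,d\mu(x).
\end{equation}
The right side is a coefficient of the ultrapower of one degree preserving operator. So it vanishes if one of $\eta,v$ lies in $\cH^\fin$ and the other is orthogonal to $\cH^\fin$. As $L^2(X)$ generates $\cE$, this proves the first part of (1). The second part follows from Lemma~\ref{lem: YB}.

For (2), fix a test operator $\Psi=\Psi(\eta,\zeta)$. Let $v$ be $\zeta$ or one of the $w_h$. By \eqref{eq: CCR}, $v$ is killed by all right annihilation operators. Let $c\in N$ and $d\in M$ be Wick words with analytic letters. By \eqref{eq: Fock exchange},
$$\la cg'd^*,\Psi(\eta,v)g\ra=\lim_n\int_X\overline{g'}g\,\la\cF_q(T_x)\eta_n\ot\cF_q(T_x)c\Omega,\ v_n\ot\Omega d\ra\,d\mu(x),$$
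where $\ot$ denotes concatenation. Use \eqref{eq: CCR} to put the right creation and annihilation operators in normal order. The inner product becomes
$$\la\cF_q(T_x)\eta_n,v_n\ra\,\la\cF_q(T_x)c\Omega,\Omega d\ra$$
plus finitely many errors. Each error is bounded by a constant times $\|r(T_xk)^*v_n\|$ or $\|r(T_x^*k')^*\eta_n\|$, with $k$ and $k'$ fixed. The integrals of these errors tend to $0$, as one sees by approximating $x\mapsto T_xk$ and $x\mapsto T_x^*k'$ with simple functions. It follows that
$$\Psi(\eta,v)g=\phi_vg,$$
where $\phi_v\in L^\infty(X)$ is the weak$^*$ limit of $x\mapsto\la\cF_q(T_x)\eta_n,v_n\ra$. The same approximation gives $\phi_{w_h}=0$, since $\eta$ is primitive. So $A(h)g=0$, and by passing to $\bar\cE$ we get the analogous statement on the left.

Put $X_\Psi=\{\phi_\zeta\neq0\}$. Then $\cE_\Psi=1_{X_\Psi}\cE$ and $L^2(X_\Psi)\subset\cG_\Psi$. Apply \eqref{eq: moments} to $k^{\ot n}$ and $h^{\ot n}$ for $n=1,2$. It shows that the compression of $C(k,h)^n$ to $L^2(X_\Psi)$ is multiplication by $\la T_xk,h\ra^n$. Hence $L^2(X_\Psi)$ reduces $C(k,h)$. As it generates $\cE_\Psi$, formula \eqref{eq: coefficient} forces $L^2(X_\Psi)=\cG_\Psi$, with $\int f\,dF=f(T)$ on this space.

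All of this also holds in the target of $Z$. The map $Z$ intertwines $\Psi$ and the two actions, and therefore the operators $a(k)$, $b(h)$, $C(k,h)$ and the spectral measures. So $Zf(T)=f(T)Z$ on $\cG_\Psi$, and hence on $\cE_\Psi$. These spaces span $\cE$.
\end{proof}

\section{Structural results for subfactors}\label{sec: structure}

Put $\tilde M=M\ovt\B(\ell^2)$ and view $M$ as a corner of $\tilde M$. For a nonzero projection $e\in\tilde M$, set $\cM=e\tilde Me$ and let $\cX=e(\ell^2\ot L^2M)$ be the corresponding $\cM$-$M$ equivalence bimodule. An $M$-$M$ bimodule $\cE$ has an amplification $\cE^e=\cX\ot_M\cE\ot_M\bar\cX$. Since $\cM^\omega=e(M^\omega\ovt\B(\ell^2))e$, we have $\cH_\cM=(\cH_M)^e$, and $\Sigma_{\cE^e}$ is the amplification of $\Sigma_\cE$. We write $\cH_\cM^\fin$ and $\cH_\cM^\infty$ for the amplifications of $\cH_M^\fin$ and $\cH_M^\infty$.

Let $\sL_\R\subset\sH_\R$ be an infinite dimensional subrepresentation and $M_\sL=\Gamma_q(\sL_\R,U)''\subset M$. Let $G$ be a compact group of orthogonal operators on $\sL_\R$ commuting with $U$. It acts on $M_\sL$ by $\alpha_g=\Gamma_q(g)$. Given an irreducible projective unitary representation $\pi$ of $G$ on $\C^n$, put
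$$Q=(M_\sL\ot\M_n)^G,\qquad\tilde Q=Q\ovt\B(\ell^2)\subset\tilde M,$$
where $G$ acts by $\alpha\ot\Ad\pi$ and we identify $\C^n\ot\ell^2$ with $\ell^2$. We call $P\subset\cM$ an \emph{orbifold subfactor} if, for some $\sL_\R$, $G$ and $\pi$, there is $v\in\tilde M$ with
$$v^*v=e,\qquad vv^*\in\tilde Q,\qquad vPv^*=vv^*\tilde Qvv^*.$$

\begin{thm}\label{thm: subfactors}
Let $q\in(-1,1)\setminus\{0\}$, let $U$ be any representation, and let $P\subset\cM$ be an irreducible subfactor with expectation. The following are equivalent.
\begin{enumerate}
\item The factor $P$ fails {\rm(AO)}.
\item The subspace $\cH_P\subset\cH_\cM$ is not orthogonal to $\cH_\cM^\fin$.
\item The subfactor $P$ is an orbifold subfactor.
\end{enumerate}
In that case $\sL_\R$ and $G$ are determined by $P\subset\cM$. If $U$ is trivial and $e\in M$, these conditions hold if and only if $P$ is not biexact.
\end{thm}

We begin with the examples. The sequence constructed below stays bounded however fast the spectrum of $U$ escapes to infinity.

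\begin{lem}\label{lem: examples}
With $\sL_\R$, $G$ and $\pi$ as above, $M_\sL^G$ fails {\rm(AO)}, and $Q$ is a factor that fails {\rm(AO)}.
\end{lem}
\begin{proof}
We may assume $\sL=\sH$. Let $\sL_j$, $j\geq0$, be the spectral subspace of $\Delta$ for $(2^{-j-1},2^{-j}]$. These spaces are $G$-invariant and their sum is infinite dimensional. Choose irreducible $G$-subspaces $\sE_n$, each inside some $\sL_j$, such that the $\sE_n$ are pairwise orthogonal and so are the $S\sE_n$. If infinitely many $\sL_j$ are nonzero, take them in distinct $\sL_j$. Otherwise take them in an infinite dimensional $\sL_j$, with $\sE_n$ orthogonal to $\sE_m+\Delta\sE_m$ for $m<n$.

Fix $n$ and an orthonormal basis $k_1,\dots,k_d$ of $\sE_n$. By Schur's lemma, $Sk_i=\varepsilon k_i'$ with $0<\varepsilon\leq1$ and $(k_i')$ orthonormal. Put $c_i=W(k_i)$, $\ell_i=\ell(k_i)$, $\ell_i'=\ell(k_i')$ and
$$y_n=\frac1{\varepsilon\sqrt d}\sum_{i=1}^d\big(c_i^*c_i-qc_ic_i^*-1+q\varepsilon^2\big)\in M^G.$$
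This element is self-adjoint, and \eqref{eq: CCR} gives
$$y_n=B_n+B_n^*+\frac{\varepsilon(1-q^2)}{\sqrt d}\sum_i\ell_i'\ell_i'^*,\qquad B_n=\frac1{\sqrt d}\sum_i(\ell_i'\ell_i-q\ell_i\ell_i').$$
Factor each of these sums as a row of creation operators times a column, and use \eqref{eq: row}. For any operators $z_n$ we get
\begin{equation}\label{eq: Khintchine}
\Big\|\sum_{n=1}^my_n\ot z_n\Big\|_{\min}\leq C_q\Big(\sum_{n=1}^m\|z_n\|^2\Big)^{1/2}.
\end{equation}
In particular $(y_n)$ is bounded. The vector $y_n\Omega=d^{-1/2}\sum_i(k_i'\ot k_i-qk_i\ot k_i')$ has norm at least $(1-|q|)^{3/2}$, and we rescale $y_n$ to make it a unit vector. Its spectrum for $\Delta$ lies in $[1/2,2]$. Hence $y=(y_n)\in(M^G)^\omega$, and $y_n\Omega=\Omega\tilde y_n$ for a bounded sequence $\tilde y_n\in M^G$.

The projections onto $\sE_n$ and $S\sE_n$ tend strongly to $0$, so $\eta=y\Omega$ is primitive of degree $2$. It lies in $L^2((M^G)^\omega\ominus M^G)$. Lemma~\ref{lem: ultrapower} gives $\la\eta,y_n\eta\tilde y_n\ra=q^4$ for every $n$, while $\|\frac1m\sum_{n\leq m}y_n\ot\tilde y_n^\op\|_{\min}\to0$ by \eqref{eq: Khintchine}. So $M^G$ fails (AO). The same holds for $Q$, which contains $M^G$ with expectation.

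Finally, $E_M(y^*xy)=\Gamma_q(q^2)(x)$ for $x\in M$. A central element of $Q$ commutes with the $y_n$, so it is fixed by $\Gamma_q(q^2)\ot\id$. It therefore lies in $\M_n^G=\C$.
\end{proof}

\begin{note}\label{note: P}
Let $P\subset\cM$ be irreducible with expectation $E$. Fix a faithful normal state $\psi=\psi\circ E$ on $\cM$. Bounded vectors and tensor products of vectors over $\cM$ refer to $\psi$. Put $\cE=\bar\cX\ot_P\cX$. Then $\cE^e=L^2\cM\ot_PL^2\cM$ has a cyclic vector $\gamma$ with $L_\gamma^*aL_\gamma=E(a)$. If $e_P$ is the projection of $\cH_\cM$ onto $\cH_P$, then \eqref{eq: exchange} gives
\begin{equation}\label{eq: Jones}
\la\eta\ot\gamma,\Sigma(\gamma\ot\zeta)\ra=\la\eta,e_P\zeta\ra,\qquad\eta,\zeta\in\cH_\cM.
\end{equation}
Since $\gamma$ is cyclic, $\cE$ is opaque if and only if $\cH_P\perp\cH_\cM^\fin$.

Call a vector $\delta$ in an $\cM$-$\cM$ bimodule \emph{admissible} if $L_\delta$ and $R_\delta$ are isometries and $L_\delta$ is left $P$-modular. Then $\Theta_\delta=L_\delta^*(\cdot)L_\delta$ is a $\psi$-preserving $P$-bimodular u.c.p.\ map on $\cM$. Hence $E\Theta_\delta=\Theta_\delta E=E$. As $\Theta_{\delta\ot\delta'}=\Theta_{\delta'}\Theta_\delta$, both
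\begin{equation}\label{eq: absorb}
\gamma\mapsto\delta\ot\gamma\qquad\text{and}\qquad\gamma\mapsto\gamma\ot\delta
\end{equation}
extend to bimodular isometries on $\cE^e$.

If $Z$ is a bimodular projection on $\cE^e$, then $L_\gamma^*ZL_\gamma$ and $R_\gamma^*ZR_\gamma$ are scalars, because $P'\cap\cM=\C$. So $Z\gamma$ is a multiple of an admissible vector. We write $\gamma=\gamma^0+\gamma^1$ according to $\cE=\cE^0\oplus\cE^1$.
\end{note}

The next lemma produces the group. Its second half adapts the classical argument that an idempotent probability measure is a Haar measure.

\begin{lem}\label{lem: group}
Suppose $\cH_P\cap\cH_\cM^\fin\neq0$. Then $\cE^0=0$, and we may write $\cE=\int_X^\oplus\cL(T_x)\,d\mu(x)$ with $\mu$ a probability measure and $\gamma=(\gamma_x)_x$ a field of admissible vectors. Moreover:
\begin{enumerate}
\item There are a nonzero subrepresentation $\sL_\R\subset\sH_\R$ and a compact group $G\subset\cO(\sL_\R)$ commuting with $U$ such that the law $\nu$ of $T_x$ is the Haar measure of $G$. Here elements of $G$ are extended by $0$ on $\sH\ominus\sL$.
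\item For almost every $(x,x')$, the vector $\gamma_x\ot\gamma_{x'}$ lies in the amplification of the sub-bimodule generated by $\xi_{T_x}\ot\xi_{T_{x'}}$.
\end{enumerate}
\end{lem}
\begin{proof}
Take a unit vector $\eta\in\cH_P\cap\cH_\cM^\fin$. Since $\Sigma$ is a contraction, \eqref{eq: Jones} gives $\Sigma(\gamma\ot\eta)=\eta\ot\gamma$. By naturality $\Sigma(\gamma^0\ot\eta)=\eta\ot\gamma^0$, and this vector is zero because $\cE^0$ is opaque. Its norm is $\|\gamma^0\|$, so $\cE^0=0$.

Theorem~\ref{thm: bimodules} now gives the direct integral. As $\gamma$ is cyclic, $\gamma_x\neq0$ almost everywhere, and we rescale the measure so that $\|\gamma_x\|=1$. For every Borel set $Y\subset X$, the vector $1_Y\gamma$ is a multiple of an admissible vector. Testing on countable dense subalgebras shows that almost every $\gamma_x$ is admissible.

Let $\lambda_m(x,x')$ be the squared norm of the $m$-th component of the unit vector $\gamma_x\ot\gamma_{x'}$ in the decomposition of Lemma~\ref{lem: fusion}. Apply Proposition~\ref{prop: uniqueness}(2) to the isometries \eqref{eq: absorb}, with $\delta=\gamma_{x'}$ and with $\delta=\gamma_x$. For bounded Borel $f$ we obtain
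\begin{align}
\int f\,d\nu&=\int\sum_m\lambda_m(x,x')f(q^mT_{x'}T_x)\,d\mu(x)\quad\text{for a.e. }x',\label{eq: left inv}\\
\int f\,d\nu&=\int\sum_m\lambda_m(x,x')f(q^mT_{x'}T_x)\,d\mu(x')\quad\text{for a.e. }x.\label{eq: right inv}
\end{align}
Let $\sL$, respectively $\sL'$, be the smallest closed subspace containing the range of almost every $T_x$, respectively $T_x^*$. We have $\sL\neq0$, since $\cL(0)$ is opaque. Take an orthonormal basis $(h_i)$ of $\sH$ and use $f(T)=\sum_i2^{-i}\|Th_i\|^2$ in \eqref{eq: left inv}. Since $T_{x'}$ is a contraction, it must be isometric on $\sL$, and $\lambda_0(x,x')=1$ for almost every $x$ with $T_x\neq0$. Using $f(T^*)$ in \eqref{eq: right inv} shows that almost every $T_x^*$ is isometric on $\sL'$. Thus, for almost every $x$,
$$P_\sL\leq T_x^*T_x\leq P_{\sL'}\leq T_xT_x^*\leq P_\sL.$$
So $T_x$ is a unitary on $\sL$ and vanishes on $\sH\ominus\sL$. In particular $\lambda_0=1$ almost everywhere, which is (2).

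Let $G$ be the closed subgroup of the Polish group $\cU(\sL)$ that preserves $\nu$ under left translation. By \eqref{eq: left inv}, $\nu(G)=1$. Choose a compact set $K\subset G$ with $\nu(K)>1/2$. Then $gK$ meets $K$ for every $g\in G$, so $G=KK^{-1}$ is compact and $\nu$ is its Haar measure. This measure has full support and $\cT(\sH,\sH)$ is closed. Hence $g$ and $g^*$ preserve $\sH_\R$ for every $g\in G$, and so they commute with $U$. The unit $P_\sL$ of $G$ defines the subrepresentation $\sL_\R$.
\end{proof}

\begin{lem}\label{lem: descent}
In the situation of Lemma~\ref{lem: group}, put $M_\sL=\Gamma_q(\sL_\R,U)''$. There is $v\in\tilde M$ with $v^*v=e$ and $vPv^*\subset M_\sL\ovt\B(\ell^2)$.
\end{lem}
\begin{proof}
For $g\in G$ we have $\cL(g)=L^2M\ot_{M_\sL}{}_gL^2M$, where the subscript means that $M_\sL$ acts on the left through $\alpha_g$. The operator $L_{\gamma_x}$ is the amplification of a $P$-$M$ bimodular isometry
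$$V_x:\cX\to\cX\ot_M\cL(T_x)=\cX\ot_{M_\sL}{}_gL^2M,\qquad g=T_x.$$
Fix a pair $(x,x')$ as in Lemma~\ref{lem: group}(2), with $g=T_x$ and $g'=T_{x'}$. The range of $(V_x\ot1)V_{x'}$ is contained in
$$\cX\ot_{M_\sL}{}_gL^2M_\sL\ot_{M_\sL}{}_{g'}L^2M.$$
Let $K$ be $V_x$ followed by the projection onto $\cX\ot_{M_\sL}{}_gL^2(M\ominus M_\sL)$. This map is $P$-$M_\sL$ bimodular and $(K\ot1)V_{x'}=0$. Hence $\ker K\neq0$.

So $\cY=V_x(\ker K)$ is a nonzero $P$-$M_\sL$ sub-bimodule of $\cX\ot_{M_\sL}{}_gL^2M_\sL$. The right $M$-module that it generates is $\cY\ot_{M_\sL}L^2M$, and it lies in $V_x\cX$. Since $\cX$ is an irreducible $P$-$M$ bimodule, $\cX\cong\cY\ot_{M_\sL}L^2M$. Write $\cY=e_0(\ell^2\ot L^2M_\sL)$ as a right module. The resulting unitary $\cX\to e_0(\ell^2\ot L^2M)$ is the required $v$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: subfactors}]
The implication (3)$\Rightarrow$(1) follows from Lemmas~\ref{lem: examples} and~\ref{lem: AO}. Consider the condition
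\begin{equation}\label{eq: star}
\cH_P\cap\cH_\cM^\fin\neq0.
\end{equation}
The space $L^2(P^\omega\ominus P)$ lies in $\cH_\cM^\fin\oplus\cH_\cM^\infty$. If \eqref{eq: star} fails, the projection to $\cH_\cM^\infty$ is injective on it. Then polar decomposition and Lemma~\ref{lem: ultrapower} show that $P$ satisfies (AO). So (1) implies \eqref{eq: star}, which implies (2). We prove next that \eqref{eq: star} implies (3), and then that (2) implies (1).

Assume \eqref{eq: star}. By Lemma~\ref{lem: descent} we may suppose $P\subset e(M_\sL\ovt\B(\ell^2))e$. This inclusion is irreducible, has an expectation, and still satisfies \eqref{eq: star}. In particular $\dim(\sL)=\infty$. Lemma~\ref{lem: group} associates to it a bimodule $\cE_1$ and a subrepresentation $\sL_1\subset\sL$. We have
$$\cE=L^2M\ot_{M_\sL}\cE_1\ot_{M_\sL}L^2M,$$
and the outer factors are the Fock bimodules of the projection $\sH\to\sL$ and of the inclusion $\sL\to\sH$. By Lemma~\ref{lem: fusion}, $\cE$ embeds in a Fock bimodule whose contractions all have range in $\sL_1$. Proposition~\ref{prop: uniqueness} gives $\sL_1=\sL$. Replacing $M$ with $M_\sL$, we may therefore assume $\sL=\sH$.

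Let $\tilde G$ be the closed subgroup of $G\times\cU(\cX)$ consisting of the pairs $(g,w)$ such that $w$ commutes with $P$ and $w(\xi a)=(w\xi)\alpha_g(a)$ for $\xi\in\cX$, $a\in M$. Now $\cL(g)={}_gL^2M$, and each $V_x$ is onto because its target is irreducible. For $g=T_x$, the unitary $w_x=V_x^*(1\ot\cF_q(g))$ gives an element $(g,w_x)\in\tilde G$ with $\Theta_{\gamma_x}=\Ad w_x$. So the image of $\tilde G$ in $G$ is a subgroup of full measure, and hence equals $G$. The kernel is the circle group, by irreducibility. The open mapping theorem for Polish groups shows that $\tilde G$ is compact. Since $E=\int\Theta_{\gamma_x}\,d\mu(x)$, the fixed point algebra of $\tilde G$ in $\cM$ is exactly $P$.

The group $\tilde G$ acts on the space of bounded right modular maps $\cX\to L^2M$ by $b\mapsto\cF_q(g)bw^*$. By the Peter-Weyl theorem this space contains a finite dimensional irreducible subspace. Let $\pi$ be the contragredient representation, on $\C^n$. It defines an irreducible projective representation of $G$. A basis of the subspace gives a nonzero right modular map $\cX\to\C^n\ot L^2M$ that intertwines $w$ and $\pi(g,w)\ot\cF_q(g)$. We finish with Connes' $2\times2$ matrix trick. The right modular operators on $\cX\oplus(\ell^2\ot\C^n\ot L^2M)$ that commute with $\tilde G$ form a von Neumann algebra with diagonal corners $P$ and $\tilde Q$. The first is a factor, the second is properly infinite, and the off-diagonal corner is nonzero. So the unit of the first is equivalent to a projection in the second. This proves (3).

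Assume (2). Then $\gamma^1\neq0$, and $\delta=\gamma^1/\|\gamma^1\|$ is admissible. The isometry $\gamma\mapsto\delta\ot\gamma$ sends $\gamma^1$ to the projection of $\delta\ot\gamma$ onto the amplification of $(\cE^1\ot_M\cE)^1$. By Proposition~\ref{prop: uniqueness}(1), this is also the projection of $\delta\ot\gamma^1$. Comparing norms, we see that it equals $\delta\ot\gamma^1$. Hence $\Theta_\delta^2=\Theta_\delta$. So $\Theta_\delta$ is an expectation onto an irreducible subfactor $P_1\supset P$. The map $E-\|\gamma^1\|^2\Theta_\delta$ is completely positive, so $P\subset P_1$ has finite index. The bimodule attached to $P_1$ is $\cE^1$, which is a Fock bimodule and is not opaque. By \eqref{eq: Jones} and Proposition~\ref{prop: uniqueness}(1), $e_{P_1}$ preserves $\cH_\cM^\fin$ and does not vanish on it. Thus $P_1$ satisfies \eqref{eq: star}, hence (3), hence (1). By Lemma~\ref{lem: AO}, $P$ fails (AO) as well.

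For uniqueness, suppose $P$ is a corner of $\tilde Q$. Its unique expectation is the average over $G$ of the u.c.p.\ maps $\Gamma_q(g)\ot\Ad\pi(g)\ot\id$, with $g$ extended by $0$. So $\cE$ embeds in $\int_G^\oplus\cL(g)\,dg$, and $\gamma$ is sent to a field of unit vectors. By Proposition~\ref{prop: uniqueness}, $G$ is the support of $\nu$, and its unit is $P_\sL$.

Finally, let $U$ be trivial and $e\in M$. If $P$ is biexact then (1) fails, by Lemma~\ref{lem: AO}. Conversely, if (2) fails, each $\Pi_n$ maps the unit ball of $P$ to a relatively compact subset of $L^2M$. This remains true if we enlarge $\sH$, so we may assume $\dim(\sH)=\infty$. Let $\X$ be as in the proof of Lemma~\ref{lem: ultrapower}. Recall that $\bS_\X(M)$ consists of the operators whose commutators with $JMJ$ lie in the closure of $\X$ for the norm $\|T\|_{\infty,1}=\sup\{|\la a\Omega,Tb\Omega\ra|:a,b\in M,\ \|a\|,\|b\|\leq1\}$. The system $\bS(P)$ is defined in the same way from the compact operators, and $P$ is biexact if $P\subset\bS(P)$ is $P$-nuclear \cite{DP23}. By \cite[Proposition 3.2]{DY26}, the inclusion $M\subset\bS_\X(M)$ is $M$-nuclear.

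Compression to $L^2P$ is bimodular for $P$ and $JPJ$, normal on $M$, and bounded for $\|\cdot\|_{\infty,1}$. By the compactness above, it sends $\X$ into the $\|\cdot\|_{\infty,1}$-closure of the compact operators. It therefore maps $\bS_\X(M)$ into $\bS(P)$. Since it is the identity on $P$, the inclusion $P\subset\bS(P)$ is $P$-nuclear.
\end{proof}

\begin{cor}\label{cor: all subfactors}
Let $q\in(-1,1)\setminus\{0\}$ and let $P\subset M$ be any subfactor with expectation. Exactly one of the following holds.
\begin{enumerate}
\item The factor $P$ satisfies {\rm(AO)}. If $U$ is trivial, it is biexact.
\item The algebra $P'\cap M$ is atomic, and $Pe\subset eMe$ is an orbifold subfactor for every minimal projection $e\in P'\cap M$.
\end{enumerate}
\end{cor}
\begin{proof}
The two cases exclude each other by Theorem~\ref{thm: subfactors}. An amenable $P$ is biexact, so suppose $P$ is not amenable. A diffuse direct summand of $P'\cap M$ would contain a diffuse abelian subalgebra with expectation, and its normalizer would contain a copy of $P$ with expectation. This is impossible, since every corner of $M$ is strongly solid \cite[Theorem C]{Is26}. So $P'\cap M$ is atomic. For each minimal projection $e$, Theorem~\ref{thm: subfactors} applies to $Pe\cong P$.
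\end{proof}

\begin{cor}\label{cor: index}
Let $q\in(-1,1)\setminus\{0\}$ and $\dim(\sH_\R)=\infty$. Every irreducible finite index subfactor $P\subset M$ is the fixed point algebra of a finite group of inner perturbations of Bogoliubov automorphisms. In particular its index is an integer.
\end{cor}
\begin{proof}
By Lemmas~\ref{lem: examples} and~\ref{lem: AO}, $P$ fails (AO). Finite index gives $\cL(1)=L^2M\subset\cE$, so $\nu(\{1\})>0$ by Proposition~\ref{prop: uniqueness}. Hence $\sL=\sH$ and $G$ is finite. The proof of Theorem~\ref{thm: subfactors} shows that $P$ is the fixed point algebra of the automorphisms $\Ad w$, $(g,w)\in\tilde G$. Each of them is an inner perturbation of $\alpha_g$, and the nontrivial ones are outer because $P$ is irreducible.
\end{proof}

\section{Non-isomorphism results}\label{sec: iso}

Lemma~\ref{lem: examples}, with $G$ trivial, already removes the spectral assumption from \cite[Corollary 5.3]{DT25}. Applying Theorem~\ref{thm: bimodules} to the bimodule of an embedding gives a complete classification, which contains the main theorem of \cite{DY26} for separable Hilbert spaces.

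\begin{thm}\label{thm: classification}
Let $N=\Gamma_p(\sK_\R,V)''$ with $p\in(-1,1)\setminus\{0\}$ and $\dim(\sK_\R)=\infty$. Let $M=\Gamma_q(\sH_\R,U)''$ be any $q$-Araki-Woods factor, with $q\in(-1,1)$.
\begin{enumerate}
\item The factor $N$ embeds in $M$ with expectation if and only if $p=q$ and $V$ is equivalent to a subrepresentation of $U$.
\item The factor $N$ is isomorphic to an amplification of $M$ if and only if $p=q$ and $V$ is equivalent to $U$.
\end{enumerate}
\end{thm}
\begin{proof}
The conditions are sufficient by second quantization. Conversely, $N$ fails (AO) by Lemma~\ref{lem: examples}, so in both cases $q\neq0$ by Lemma~\ref{lem: AO}. In case (1) we cut by a minimal projection of the relative commutant, using Corollary~\ref{cor: all subfactors}. Thus in both cases $N$ is an irreducible subfactor with expectation of some $\cM=e\tilde Me$, and $\cX$ is an irreducible $N$-$M$ bimodule.

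By Lemma~\ref{lem: ultrapower}, $\cH_N^\fin$ is not weakly coarse. So it is not contained in $\cH_\cM^\infty$, and hence it is not orthogonal to $\cH_\cM^\fin$. With $\psi$ as in Notation~\ref{note: P}, the $N$-$\cM$ bimodule $L^2\cM$ satisfies
$$\la\eta\ot\psi^{1/2},\Sigma(\psi^{1/2}\ot\zeta)\ra=\la\eta,\zeta\ra,\qquad\eta\in\cH_N,\ \zeta\in\cH_\cM.$$
It follows that $\cX$ is not opaque. By Theorem~\ref{thm: bimodules} and irreducibility, $p=q$ and $\cX\cong\cL(T)$ for some $T\in\cT(\sK,\sH)$.

The expectation gives an inclusion of $N$-$N$ bimodules
$$\cL(1)=L^2N\subset\cX\ot_M\bar\cX=\cL(T)\ot_M\cL(JT^*J).$$
The bimodule $L^2N$ is irreducible, and it is not opaque since $\cH_N^\fin\neq0$. Lemma~\ref{lem: fusion} and Proposition~\ref{prop: uniqueness} give $JT^*JT=1$. As both factors are contractions, $T$ is an isometry and $T^*=JT^*J$. So $T^*\sH_\R\subset\sK_\R$, and $T$ intertwines $V$ and $U$. This proves (1).

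Now $\cL(T)$ is $L^2M$ with $N$ acting through the embedding $\Gamma_q(T)$. In case (2), $N$ is the whole commutant of the right action on $\cX$. Hence $\Gamma_q(T)$ is onto and $T$ is unitary.
\end{proof}

Neither assumption on $N$ can be dropped. Theorem~\ref{thm: classification} fails for $p=0$ by the classification of almost periodic free Araki-Woods factors \cite{Sh97}. It fails for finite dimensional $\sK_\R$ and small $|p|$ by free transport \cite{GS14,Nel15}.

\begin{thebibliography}{BCKW23}

\bibitem[AH14]{AH14} H.~Ando and U.~Haagerup, \emph{Ultraproducts of von Neumann algebras}, J. Funct. Anal. \textbf{266} (2014), 6842--6913.

\bibitem[BCKW23]{BCKW23} M.~Borst, M.~Caspers, M.~Klisse, and M.~Wasilewski, \emph{On the isomorphism class of $q$-Gaussian ${\rm C}^*$-algebras for infinite variables}, Proc. Amer. Math. Soc. \textbf{151} (2023), 737--744.

\bibitem[BHV18]{BHV18} R.~Boutonnet, C.~Houdayer, and S.~Vaes, \emph{Strong solidity of free Araki-Woods factors}, Amer. J. Math. \textbf{140} (2018), 1231--1252.

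\bibitem[BKS97]{BKS97} M.~Bo\.zejko, B.~K\"ummerer, and R.~Speicher, \emph{$q$-Gaussian processes: non-commutative and classical aspects}, Comm. Math. Phys. \textbf{185} (1997), 129--154.

\bibitem[BO08]{BO08} N.~Brown and N.~Ozawa, \emph{${\rm C}^*$-algebras and finite-dimensional approximations}, Grad. Stud. Math. 88, Amer. Math. Soc., 2008.

\bibitem[BS91]{BS91} M.~Bo\.zejko and R.~Speicher, \emph{An example of a generalized Brownian motion}, Comm. Math. Phys. \textbf{137} (1991), 519--531.

\bibitem[Cas23]{Cas23} M.~Caspers, \emph{On the isomorphism class of $q$-Gaussian ${\rm W}^*$-algebras for infinite variables}, C. R. Math. Acad. Sci. Paris \textbf{361} (2023), 1711--1716.

\bibitem[DP23]{DP23} C.~Ding and J.~Peterson, \emph{Biexact von Neumann algebras}, arXiv:2309.10161.

\bibitem[DT25]{DT25} C.~Ding and H.~Tan, \emph{Structural and non-isomorphism results for $q$-Araki-Woods factors}, arXiv:2509.21636.

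\bibitem[DY26]{DY26} C.~Ding and Z.~Yang, \emph{Non-isomorphism of $q$-Gaussian von Neumann algebras in infinite variables}, arXiv:2609.07052.

\bibitem[GS14]{GS14} A.~Guionnet and D.~Shlyakhtenko, \emph{Free monotone transport}, Invent. Math. \textbf{197} (2014), 613--661.

\bibitem[Hia03]{Hia03} F.~Hiai, \emph{$q$-deformed Araki-Woods algebras}, Operator algebras and mathematical physics (Constan\c ta, 2001), Theta, Bucharest, 2003, 169--202.

\bibitem[HR11]{HR11} C.~Houdayer and \'E.~Ricard, \emph{Approximation properties and absence of Cartan subalgebra for free Araki-Woods factors}, Adv. Math. \textbf{228} (2011), 764--802.

\bibitem[Is26]{Is26} Y.~Isono, \emph{A boundary approach to rigidity of $q$-Araki--Woods factors}, arXiv:2610.27520.

\bibitem[KN11]{KN11} M.~Kennedy and A.~Nica, \emph{Exactness of the Fock space representation of the $q$-commutation relations}, Comm. Math. Phys. \textbf{308} (2011), 115--132.

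\bibitem[KSW23]{KSW23} M.~Kumar, A.~Skalski, and M.~Wasilewski, \emph{Full solution of the factoriality question for $q$-Araki-Woods von Neumann algebras via conjugate variables}, Comm. Math. Phys. \textbf{402} (2023), 157--167.

\bibitem[LS23]{LS23} H.~W.~Lin and D.~Stanford, \emph{A symmetry algebra in double-scaled SYK}, arXiv:2307.15725.

\bibitem[Nel15]{Nel15} B.~Nelson, \emph{Free monotone transport without a trace}, Comm. Math. Phys. \textbf{334} (2015), 1245--1298.

\bibitem[OP10]{OP10} N.~Ozawa and S.~Popa, \emph{On a class of ${\rm II}_1$ factors with at most one Cartan subalgebra}, Ann. of Math. (2) \textbf{172} (2010), 713--749.

\bibitem[Sh97]{Sh97} D.~Shlyakhtenko, \emph{Free quasi-free states}, Pacific J. Math. \textbf{177} (1997), 329--368.

\bibitem[Ta03]{Ta03} M.~Takesaki, \emph{Theory of operator algebras II}, Springer, 2003.

\bibitem[Wa17]{Wa17} M.~Wasilewski, \emph{$q$-Araki-Woods algebras: extension of second quantisation and Haagerup approximation property}, Proc. Amer. Math. Soc. \textbf{145} (2017), 5287--5298.

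\end{thebibliography}

\end{document}
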